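\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bS}{\mathbb S}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\bP}{\mathbf P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Cc}{C_c^\infty}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\EP}{EP}

\title{Deligne--Lusztig duality for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

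\begin{document}

\begin{abstract}
Bernstein, Bezrukavnikov and Kazhdan computed $\RHom_G(M,\Cc(G))$ for a reductive $p$-adic group $G$ by means of the Deligne--Lusztig complex. We prove such a formula for every homogeneous spherical variety $X$: up to a shift, the Grothendieck--Serre dual of $\Cc(X)$ over the Bernstein center is a complex formed by the boundary degenerations of $X$. The group need not be split, $X$ need not be symmetric or wavefront, and integral and modular coefficients are allowed. We apply this to homological multiplicities of Aubert--Zelevinsky duals and to the Cohen--Macaulay property of $\Cc(X)$.
\end{abstract}

\maketitle

\section{Introduction}

This note extends the relation between homological and Deligne--Lusztig dualities from a reductive $p$-adic group to its spherical varieties.

Let $F$ be a finite extension of $\Q_p$ and let $G$ be the group of $F$-points of a connected reductive group $\bG$. The Deligne--Lusztig complex $DL(M)$ of a smooth $G$-module has in degree $j$ the sum of the modules $i_Pr_P(M)$ over standard parabolic subgroups of corank $j$; here $i_P$ is parabolic induction and $r_P$ is the Jacquet functor. The main theorem of \cite{BBK} says that, for a complex $M$ with admissible cohomology and coefficients of characteristic zero,
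\begin{equation}\label{bbk}
\RHom_G(M,\Cc(G))[r]\cong DL(\check M),
\end{equation}
where $r$ is the split rank of the center.

We replace the space $G$ in $\Cc(G)$ by $X=\bX(F)$, where $\bX$ is a \emph{spherical} $\bG$-variety. By this we mean that $\bX$ is homogeneous, has an $F$-point, and contains an open orbit of a minimal parabolic $F$-subgroup. It need not be spherical over $\overline F$. Attached to $X$ are a finite set $\Sigma$ of spherical roots, the dimension $r$ of the linear part of its valuation cone, and a boundary degeneration $X_I$ for each $I\subset\Sigma$. We index degenerations by the roots which are sent to infinity, so $X_\emptyset=X$. Let $\cM(X_I)$ be the module of smooth compactly supported measures on $X_I$. We construct a complex
$$\fD_X=\Big[\ \cM(X_\Sigma)\to\cdots\to\bigoplus_{|I|=1}\cM(X_I)\to\cM(X)\ \Big]$$
in degrees $-|\Sigma|,\dots,0$, whose differential is a signed sum of cospecialization (or Bernstein) maps. Set
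$$DL_X(M)=\RHom_G(\fD_X,M).$$

The coefficient ring $k$ may be a field of characteristic zero or a noetherian $\Z_\ell$-algebra with $\ell\ne p$. In particular it may be any field of characteristic different from $p$. The contragredient $\check M$ is understood in the derived sense, and $\bS$ denotes Grothendieck--Serre duality over the Bernstein center. Our main result is the following.

\begin{Thm}\label{main}
Let $\bX$ be a spherical $\bG$-variety.

a) For bounded complexes $M$ with admissible cohomology there is a functorial isomorphism
$$\RHom_G(M,\Cc(X))[r]\cong DL_X(\check M).$$

b) In the derived category of smooth $G$-modules,
$$\Cc(X)[r]\cong\bS(\fD_X).$$
Consequently $\RHom_G(M,\Cc(X))[r]\cong DL_X(\bS M)$ for every bounded complex $M$.
\end{Thm}

When $X$ is a group, acted on by left and right translations, we recover \eqref{bbk}; see \S\ref{group}. Other treatments of that case are in \cite{SS} and \cite{Bez}, and covering groups are discussed in \cite{FP}. As far as we know, Theorem \ref{main} is new already for symmetric spaces of split groups and $k=\CC$.

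The proof occupies section \ref{proof}. Two of its ideas come from \cite{BBK}: one resolves compactly supported functions by germs of functions at infinity, and one kills the error terms by inverting a polynomial in a translation operator by a power series. In \cite{BBK} the translation is a central element of a Levi subgroup, and the polynomial comes from admissibility of Jacquet modules. For general $X$ the degenerations are not controlled by parabolic subgroups in this way, and even the differential of $\fD_X$ has to be constructed. Cospecialization maps were obtained in \cite{BK} for groups, in \cite{SV} for wavefront varieties of split groups, and in \cite{Del2} for symmetric spaces; see also \cite{YD}. Their existence in general is recorded as unknown in \cite[\S7.1.1]{Dis}.

We place all the $X_I$ in one smooth family. The orbits of a compact open subgroup $K$ form an \'etale space over the base, and this gives compatible coordinates on all the sets $K\backslash X_I$. In these coordinates both the cospecialization maps and the required polynomials come from finite generation of $\cM(X_I)^K$ over the Hecke algebra. For symmetric and wavefront varieties, finite generation results are available in \cite{AAG,Del1,SV}. Since we have no reference for the generality needed here, we include a proof in \S\ref{fg}.

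In section \ref{alg} we compute all the groups $\Ext^i_G(\Cc(X),\widehat M)$, where $\widehat M$ is the Aubert--Zelevinsky dual of an irreducible module $M$, in terms of $\check M$ and the degenerations. We also show that the Cohen--Macaulay property of $\Cc(X)$ is equivalent to an exactness property of $\fD_X$.

We do not treat varieties twisted by a Whittaker character, nor local fields of positive characteristic (which are allowed in \cite{BBK}).

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Notation}\label{nota}
Let $\varpi$ be a uniformizer of $F$ and $q$ the order of the residue field. For a variety denoted by a boldface letter, the ordinary letter denotes its $F$-points. Fix a minimal parabolic subgroup $\bP_0\subset\bG$. The letter $K$ stands for an open pro-$p$ subgroup of $G$, and $H_K$ for the algebra of $K$-biinvariant compactly supported measures. We pass between left and right modules by $g\mapsto g^{-1}$.

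We identify a $K$-orbit in $X$ with its invariant measure of mass one. Thus $\cM(X)^K$ is the free $k$-module on $K\backslash X$, and its linear dual is the module of all $K$-invariant functions.

We use the following facts.
\begin{enumerate}
\item Over a noetherian $\Z[1/p]$-algebra, $H_K$ is noetherian and parabolic induction preserves finite generation \cite[Corollaries 1.4, 1.5]{DHKM}.
\item Over $k$, the algebra $H_K$ is finite over its center, which is a finitely generated $k$-algebra \cite{Ber}, \cite[Theorem 1.1]{DHKM}.
\item The category of smooth modules is the product of its summands of fixed depth, and each summand has a finitely generated projective generator \cite[Appendix]{Dat}. Hence, for small $K$, the functor $M\mapsto M^K$ identifies a given summand with modules over a direct factor of $H_K$.
\end{enumerate}

Let $Z$ be the center of one such summand. Let $\omega_Z$ be the $!$-pullback of $k$ to $\operatorname{Spec}Z$, represented by a bounded below complex of injective $Z$-modules. For $M$ in this summand, $\bS M$ is the smooth part of $\Hom_Z(M,\omega_Z)$. In general we take the direct sum over the summands. We have
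\begin{equation}\label{sym}
\RHom_G(M,\bS M')\cong\RHom_G(M',\bS M),
\end{equation}
since on a summand both sides are $\RHom_Z(M^K\otimes^L_{H_K}M'^K,\omega_Z)$.

Grothendieck duality gives two more formulas. If $R=k[x_1,\dots,x_d]\to Z$ is a finite homomorphism, then $\omega_Z\cong\RHom_R(Z,R)[d]$, so
\begin{equation}\label{poly}
(\bS M)^K\cong\RHom_R(M^K,R)[d].
\end{equation}
Also, the natural map $\RHom_k(Z,k)\to\omega_Z$ induces an isomorphism on $\RHom_Z$ from any bounded complex whose cohomology is finite over $k$. Therefore
\begin{equation}\label{adm}
\bS M\cong\check M\quad\text{if $M$ is bounded with admissible cohomology.}
\end{equation}

\subsection{The family of boundary degenerations}
Let $\bX^\circ$ be the open $\bP_0$-orbit. We need the following results of Knop and Kr\"otz \cite{KK}; for split groups see also \cite[\S2]{SV}.

(i) The local structure theorem makes $\bX^\circ$ a principal bundle under a split torus $\mathbf A$, whose action commutes with $\bP_0$. The valuation cone $\cZ\subset X_*(\mathbf A)_\Q$ is a Weyl chamber. We choose signs so that $\cZ$ is given by the inequalities $\sigma\ge0$, $\sigma\in\Sigma$, where $\Sigma$ is a linearly independent set of characters.

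(ii) Let $\mathbf A_0\subset\mathbf A$ be the subtorus corresponding to $\cZ\cap(-\cZ)$; its dimension is $r$. Its action extends to an action on $\bX$ by $\bG$-automorphisms. The maximal split central torus of $\bG$ acts on $\bX$ through $\mathbf A_0$.

(iii) A strictly convex rational cone $\mathcal C\subset\cZ$, with affine toric variety $\mathbf A(\mathcal C)$, determines an equivariant embedding $\bX(\mathcal C)$ of $\bX$. It is covered by the $\bG$-translates of an open \emph{chart} $\bX^\circ\times^{\mathbf A}\mathbf A(\mathcal C)$. If $\cZ$ is strictly convex, the space of $F$-points of $\bX(\cZ)$ is compact.

For $\bX\times\Gm^n$ and $\bX/\mathbf A_0$, the torus and the cone are obtained from those of $\bX$ by taking the product and the quotient, respectively.

Choose cocharacters $\nu_\sigma$ of $\mathbf A$ with $\langle\sigma,\nu_\sigma\rangle>0$ and $\langle\sigma',\nu_\sigma\rangle=0$ for $\sigma'\ne\sigma$. Let $\nu:\Gm^\Sigma\to\mathbf A$ be their product, and let $1_\sigma$ be the basis vectors of $\Z^\Sigma$. Let $\cX$ be the embedding of the $\bG\times\Gm^\Sigma$-variety $\bX\times\Gm^\Sigma$ given by the cone spanned by the $(\nu_\sigma,1_\sigma)$. This is a version of the degenerating families of \cite{KK,SV}. Put $\mathbf T=\Gm^\Sigma\times\mathbf A_0$.

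\begin{Prop}\label{family}
a) The projection to $\Gm^\Sigma$ extends to a smooth $\bG$-invariant morphism $\pi:\cX\to\bA^\Sigma$. Its fibers over $F$-points are spherical $\bG$-varieties.

b) The action of $\mathbf T$ extends to $\cX$ and has finite stabilizers. The action of $T$ on $\cX(F)$ is proper and cocompact.
\end{Prop}

\begin{proof}
Identify the chart $\cX^\circ$ with $\bX^\circ\times\bA^\Sigma$ so that, for $u\in\Gm^\Sigma$, the pair $(x,u)$ is the point $(\nu(u)x,u)$ of $\bX\times\Gm^\Sigma$. In these coordinates $\pi$ is the second projection, $\bP_0$ acts on the first factor, and $(t,a)\in\mathbf T$ acts by
$$(x,u)\mapsto(a\nu(t)^{-1}x,\ tu).$$
The $\bG$-translates of $\cX^\circ$ cover $\cX$, so an equivariant rational map which is regular on $\cX^\circ$ is regular everywhere. Thus $\pi$ and the $\mathbf T$-action extend, and $\pi$ is smooth. Every $\bG$-orbit in $\pi^{-1}(u)$ meets the open $\bP_0$-orbit $\bX^\circ\times\{u\}$, which proves (a). Since $(t,a)\mapsto a\nu(t)^{-1}$ is an isogeny $\mathbf T\to\mathbf A$, the stabilizers are finite and $T$ acts properly on $\cX^\circ(F)$.

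Let $\mathbf Y$ be the embedding of $\bX/\mathbf A_0$ given by its whole valuation cone, with chart $\mathbf Y^\circ$ and toric variety $\overline{\mathbf A}$. Then $Y$ is compact. Consider the natural rational map $f$ from $\cX$ to $\mathbf Y$. Locally over $\bX^\circ/\mathbf A$, it is given on the charts by
$$\mathbf A\times\bA^\Sigma\to\overline{\mathbf A},\qquad(a,u)\mapsto a\nu(u).$$
So $f$ is regular, and $f:\cX^\circ\to\mathbf Y^\circ$ is surjective with $\mathbf T$-orbits as geometric fibers. The morphism $\nu:\bA^\Sigma\to\overline{\mathbf A}$ is finite and the image of $T$ is cocompact in $A$. Hence $\cX^\circ(F)/T\to Y^\circ$ is proper.

We claim that $f^{-1}(\mathbf Y^\circ)=\cX^\circ$. Suppose $f(\xi)=f(\xi')$ with $\xi'\in\cX^\circ$. A general $g\in\bG$ moves both points into $\cX^\circ$, so $g\xi\in\mathbf Tg\xi'$ and $\xi\in\mathbf T\xi'\subset\cX^\circ$. Finally, $G$ is Zariski dense in $\bG$, so the $G$-translates of $Y^\circ$ cover $Y$. Thus, locally over the compact Hausdorff space $Y$, the action of $T$ is proper and the quotient is proper over the base. This proves (b).
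\end{proof}

Embed $B=(\Z\cup\{\infty\})^\Sigma$ in $F^\Sigma$ by $b\mapsto\varpi^b$, where $\varpi^\infty=0$. Embed $\Lambda=X_*(\mathbf T)=\Z^\Sigma\times\Z^r$ in $T$ by $\lambda\mapsto\lambda(\varpi)^{-1}$. Then $\lambda$ acts on $B$ by $b\mapsto b-\lambda$, the component in $\Z^r$ being ignored. Let $b_I\in B$ have coordinates $\infty$ on $I$ and $0$ elsewhere. The \emph{boundary degeneration} $\bX_I$ is $\pi^{-1}(b_I)$. The group $\Lambda_I=\Z^I\times\Z^r$ acts on it by $\bG$-automorphisms.

\subsection{Orbits of a compact open subgroup}

\begin{Lem}\label{etale}
Let $\mathcal Y\to Q$ be a submersion of $F$-analytic manifolds. Suppose $G$ acts analytically along the fibers, and every orbit is open in its fiber. Then $E=K\backslash\mathcal Y$ is Hausdorff and $E\to Q$ is a local homeomorphism.

For $h\in H_K$, write its action on measures on the fibers as $hy=\sum_{y'}a_h(y',y)y'$. Then $a_h$ is locally constant on $E\times_QE$, and its support is proper over each factor.
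\end{Lem}

\begin{proof}
The map $K\times\mathcal Y\to\mathcal Y\times_Q\mathcal Y$, $(g,x)\mapsto(gx,x)$, is a proper submersion. So its image, the orbit relation, is open and closed. It follows that $E$ is Hausdorff and that the open map $E\to Q$ is locally injective. Write $h$ as a finite combination, with coefficients $c_j$, of the invariant measures of mass one on cosets $Kg_j$. Then $a_h(Kx',Kx)$ is the sum of those $c_j$ for which $g_jx\in Kx'$. This gives the other assertions.
\end{proof}

Now let $E=K\backslash\pi^{-1}(B)$. By Proposition \ref{family}, $\Lambda$ acts on $E$ properly and cocompactly. It acts freely because it has no torsion, so there is a compact open fundamental domain. Cut this domain into finitely many pieces which map homeomorphically onto products of points and intervals $[n,\infty]$, and translate each piece suitably. We obtain a finite set of indices $\alpha$, subsets $I_\alpha\subset\Sigma$, and continuous sections
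$$s_\alpha:B_\alpha=[0,\infty]^{I_\alpha}\times\{0\}^{\Sigma\setminus I_\alpha}\to E,$$
such that each point of $E$ is uniquely of the form $\lambda s_\alpha(b)$.

Let $O$ be the set of pairs $o=(\alpha,\lambda)$ with $\lambda\in\Lambda_{I_\alpha}$. Put $o_\sigma=\lambda_\sigma$ for $\sigma\in I_\alpha$, and $o_\sigma=-\infty$ otherwise. Let
$$O_I=\{(\alpha,\lambda)\in O:\ I\subset I_\alpha,\ \ \lambda_\sigma\ge0\text{ for }\sigma\in I_\alpha\setminus I\}.$$
Then $(\alpha,\lambda)\mapsto\lambda s_\alpha(b_I+\lambda)$ is a $\Lambda_I$-equivariant bijection $O_I\to K\backslash X_I$. In this way all the modules
$$\cM_I:=\cM(X_I)^K=k[O_I]$$
become subspaces of $k[O]$. Write $h_I$ for the action of $h\in H_K$ on $\cM_I$.

\begin{Lem}\label{model}
For every $h\in H_K$ there is $n_h\ge0$ with the following properties.

a) If $I\subset J$, $o\in O_I$, and $o_\sigma\ge n_h$ for all $\sigma\in J\setminus I$, then $o\in O_J$ and $h_Io=h_Jo$.

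b) If $o'$ occurs in $h_Io$, then $|o'_\sigma-o_\sigma|\le n_h$ for all $\sigma\in I$.
\end{Lem}

\begin{proof}
For $b\in B_\alpha$ put $a_{\alpha\alpha'\mu}(b)=a_h(\mu s_{\alpha'}(b+\mu),s_\alpha(b))$ if $b+\mu\in B_{\alpha'}$, and $a_{\alpha\alpha'\mu}(b)=0$ otherwise. By Lemma \ref{etale} these functions are locally constant, and only finitely many of them are nonzero. Since $\Lambda$ commutes with $G$,
$$h_I(\alpha,\lambda)=\sum_{\alpha',\mu}a_{\alpha\alpha'\mu}(b_I+\lambda)\,(\alpha',\lambda+\mu).$$
This gives (b). A locally constant function on the compact space $B_\alpha$ does not change when sufficiently large coordinates of its argument are replaced by $\infty$. This gives (a).
\end{proof}

\subsection{Finite generation}\label{fg}
Say that a smooth module $V$ is \emph{locally of finite type} if $V^K$ is finitely generated over $H_K$ for every $K$. By fact (1) of \S\ref{nota}, finitely generated modules have this property, and it passes to subquotients and extensions. It is also preserved by induction from a parabolic subgroup $P=LU$. Indeed, $(i_PV)^K=(i_PV')^K$, where $V'\subset V$ is generated by the invariants of a small open subgroup of $L$.

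\begin{Prop}\label{finite}
If $\bX$ is spherical, then $\Cc(X)$ and $\cM(X)$ are locally of finite type over $\Z[1/p]$, and hence over $k$.
\end{Prop}

We prove the assertion about $\Cc(X)$ by induction on the semisimple $F$-rank of $\bG$. We use the fact that $P_0$ has finitely many orbits on $X$ \cite[Corollary 1.3]{KZ}. In rank zero $G$ is compact modulo its center, so $K\backslash X$ is finite modulo the center and the assertion is clear.

Suppose the assertion is known in a given rank. Then it also holds in that rank for the twisted modules $\Cc(X,|\mathcal L|)$, where $\mathcal L$ is an equivariant algebraic line bundle. Indeed, the associated $\Gm$-torsor is spherical for $\bG\times\Gm$, and integration along its fibers presents the twisted module as a quotient on which $F^\times$ acts by a character. For the canonical bundle this gives the assertion about $\cM(X)$.

The next step follows the reduction to cuspidal modules in \cite{AAG}.

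\begin{Lem}\label{jacquet}
Let $P=LU$ be a standard parabolic subgroup. If Proposition \ref{finite} holds in the semisimple rank of $L$, then $i_Pr_P\Cc(X)$ is locally of finite type. In particular this is so for $P=P_0$.
\end{Lem}

\begin{proof}
The $P$-orbits give a finite filtration of $r_P\Cc(X)$; we use unnormalized functors here. For $x\in X$ let $\mathbf L_x$ be the image in $\mathbf L$ of the stabilizer $\bP_x$. Integration over $U$-orbits identifies the corresponding graded piece with $\Cc(L/L_x,|\mathcal L|)$ for an equivariant line bundle $\mathcal L$. The space $L/L_x$ is open and closed in $(\mathbf L/\mathbf L_x)(F)$. The group $P_0\cap L$ has finitely many orbits on it, hence an open one, so $\mathbf L/\mathbf L_x$ is spherical. Thus every graded piece is locally of finite type.
\end{proof}

In the next lemma the coefficients are complex. Let $\varepsilon\in H_K$ be the projector onto the cuspidal part. Its matrices on $\Cc(X)^K$ and $\cM(X)^K$ are transposes of each other. So the cuspidal part of either module is nonzero exactly when $a_\varepsilon\ne0$ for some $K$. The proof combines globalization, as in \cite{PS}, with vanishing of periods, in the spirit of \cite{AGR}.

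\begin{Lem}\label{cusp}
Let $\Gm$ act on a spherical variety $\bX$ by $\bG$-automorphisms. If the cuspidal part of $\Cc(X)$ is nonzero, then some positive power of this action is given by a central $F$-cocharacter of $\bG$.
\end{Lem}

\begin{proof}
Suppose that no positive power is so given.

\emph{Step 1: a linear model.} After an isogeny, $\bG=\bG'\times\mathbf S_0\times\mathbf S$, where $\bG'$ is semisimple, $\mathbf S_0$ is an anisotropic torus and $\mathbf S$ is a split torus. Embed $\bX$ in a projective space $\mathbb P(\mathbf V)$, equivariantly for $\bG\times\Gm$, so that it spans. Replace $\bX$ by its preimage in $\mathbf V\setminus0$ and add the scalars to $\mathbf S$. Integration along the fibers is surjective, so our assumptions persist.

Let $\mathbf V_i$ be the weight spaces of $\mathbf D=\mathbf S\times\Gm$, with weights $w_i$. By homogeneity, $\bX\subset\prod(\mathbf V_i\setminus0)$. By assumption, the identity component of the kernel of the $\mathbf D$-action lies in $\mathbf S$. Dividing by it, we may suppose that the $w_i$ span $X^*(\mathbf D)_\Q$.

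\emph{Step 2: passage to a number field.} Let $F_0$ be the algebraic closure of $\Q$ in $F$. It is dense in $F$. Using \'etale coordinates, one sees that the $F_0$-points of a smooth $F_0$-variety are dense in its $F$-points.

Spread out the groups, the representations $\mathbf V_i$ and the $\mathbf D$-stable subvariety $\bX\subset\prod(\mathbf V_i\setminus0)$ over a smooth $F_0$-variety $\mathbf Q$, so that the given data are the fiber at a point $z\in\mathbf Q(F)$. We may assume that in this family $\bG'$ is semisimple, $\mathbf S_0$ is a torus, $\bP_0$ is parabolic, and $\bX$ is smooth with homogeneous fibers having an open $\bP_0$-orbit. The scheme of isomorphisms between two reductive group schemes is smooth \cite[XXIV, \S1]{SGA}. So near $z$ the groups can be identified analytically with the given ones, and Lemma \ref{etale} applies to the family of varieties. Since $a_\varepsilon$ is locally constant, the cuspidal part stays nonzero near $z$. We may therefore assume $z\in\mathbf Q(F_0)$.

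Choose a cuspidal $\Phi\in\Cc(X)$ and $x_0\in\bX(F_0)$ with $\Phi(x_0)\ne0$. The algebraic data and $x_0$ are defined over a number field dense in $F$. Pass to a quadratic extension $F_1$ in which the corresponding place splits. We obtain two places $v,v'$ of $F_1$, at each of which we recover $G$ and $X$. Let $\bA_1$ be the adele ring of $F_1$.

\emph{Step 3: finiteness at $v'$.} Let $K'\subset G'$ be a special maximal compact subgroup, let $K_0$ be its product with the maximal compact subgroup of $S_0\times S$, and put $W=\Cc(X)^{K_0}$. The Hecke algebra $H'$ of $(G',K')$ is commutative, and every irreducible module with a $K_0$-fixed vector has nonzero Jacquet module $r_{P_0}$ \cite{Car}. The kernel of $\Cc(X)\to i_{P_0}r_{P_0}\Cc(X)$ is killed by $r_{P_0}$, so it has no $K_0$-fixed vector. By Lemma \ref{jacquet}, $W$ is finitely generated over $H'\otimes\CC[X_*(\mathbf S)]$. Apply the Cayley--Hamilton theorem to $\varpi\in\Gm(F)$. We find that for every maximal ideal $\mathfrak m\subset H'$,
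\begin{equation}\label{torsion}
W/\mathfrak mW\text{ is killed by a nonzero element of }\CC[X_*(\mathbf D)].
\end{equation}

\emph{Step 4: theta series.} Let $\Phi'$ be a smooth compactly supported function on the adelic points of $\mathbf V$ away from $v,v'$. For $\Psi\in W$ put
$$\theta_\Psi(g)=\sum_{x\in\bX(F_1)}(\Phi\otimes\Psi\otimes\Phi')(g^{-1}x),\qquad g\in[\bG']=\bG'(F_1)\backslash\bG'(\bA_1),$$
where $\Phi$ is placed at $v$ and $\Psi$ at $v'$. Fix $\Psi_0$ with $\Psi_0(x_0)\ne0$. As $\mathbf V(F_1)$ is discrete in $\mathbf V(\bA_1)$, we can choose $\Phi'$ so that $x_0$ gives the only nonzero term of $\theta_{\Psi_0}(1)$. Each $\theta_\Psi$ is cuspidal. Indeed, its constant term at $g$ along a unipotent radical $\mathbf U$ is obtained by applying a $\mathbf U(F)$-invariant functional to $g_v\Phi$.

For $\lambda\in X_*(\mathbf D)$ put
$$\Psi_\lambda=\lambda(\varpi)\Psi_0,\qquad|\lambda|=\sum_i|w_i(\lambda)|,\qquad\lambda^+=\sum_i\max(w_i(\lambda),0).$$
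By Step 1, $|\lambda|$ is a norm. Let $\|g\|\ge1$ be an adelic height, minimized over the coset $g\in[\bG']$. For some $N$ we have
\begin{equation}\label{bounds}
|\theta_{\Psi_\lambda}(g)|\ll(\|g\|q^{|\lambda|})^N,\qquad\quad
\theta_{\Psi_\lambda}(g)\ne0\ \Rightarrow\ q^{\lambda^+}\ll\|g\|^N.
\end{equation}
The first bound counts points of $\mathbf V(F_1)$ in an adelic box. For the second, suppose $x$ contributes to the sum. Its component $x_i\in\mathbf V_i(F_1)$ is nonzero, so the product of its local norms is at least $1$. The support condition bounds that product by a constant times a fixed power of $\|g\|$ times $q^{-w_i(\lambda)}$. Now multiply over the $i$ with $w_i(\lambda)>0$.

Archimedean derivatives of $\theta_\Psi$ are theta series of the same kind, and satisfy the first bound with the same $N$. A smooth cuspidal function of uniform moderate growth is rapidly decreasing \cite[\S I.2]{MW}. So $\theta_{\Psi_0}$ is a nonzero element of the cuspidal subspace of $L^2([\bG'])$, which decomposes discretely. Hence there is a cusp form $\varphi$, which at $v'$ is $K'$-fixed and an eigenvector of $H'$, such that
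$$\beta(\lambda)=\int_{[\bG']}\theta_{\Psi_\lambda}(g)\overline{\varphi(g)}\,dg$$
satisfies $\beta(0)\ne0$.

Rapid decay of $\varphi$ and \eqref{bounds} give $|\beta(\lambda)|\ll_nq^{N|\lambda|-n\lambda^+}$ for every $n$. Put $w=\sum w_i$, so that $w(\lambda)=2\lambda^+-|\lambda|$. Then
$$\gamma(\lambda):=q^{(N+1)w(\lambda)}\beta(\lambda)=O(q^{-|\lambda|}),$$
so $\gamma$ is summable. By \eqref{torsion}, $\beta$ satisfies a nontrivial linear recurrence with constant coefficients, and hence so does $\gamma$. The Fourier transform of $\gamma$ is thus a continuous function on a compact torus whose product with a nonzero trigonometric polynomial vanishes. Hence $\gamma=0$, contradicting $\beta(0)\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Work over $\Z[1/p]$, and let $V$ be the kernel of the map $\Cc(X)\to\bigoplus_{P\ne G}i_Pr_P\Cc(X)$, with $P$ standard. By induction and Lemma \ref{jacquet}, it suffices to show that $V^K$ is finitely generated. The elements of $V$ are cuspidal as complex valued functions.

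The $\sigma$-th factor $\Gm\subset\mathbf T$ acts on $\bX_{\{\sigma\}}$. No positive power of this action is central, because the split center acts through $\mathbf A_0$ and $\mathbf T$ has finite stabilizers. So $\varepsilon_{\{\sigma\}}=0$ by Lemma \ref{cusp}. By Lemma \ref{model}(a), for $f\in V^K$ we have $f(o)=f(\varepsilon_\emptyset o)=0$ as soon as $o_\sigma\ge n_\varepsilon$ for some $\sigma$. The remaining points of $O_\emptyset$ form finitely many $\Z^r$-orbits. Hence $V^K$ is finitely generated over the noetherian ring $\Z[1/p][\Z^r]$. If $V\ne0$, Lemma \ref{cusp} applied to $\bX$ shows that a subgroup of finite index in $\Z^r$ acts by central elements of $G$. This finishes the proof.
\end{proof}

\subsection{The cospecialization complex}
We return to coefficients in $k$. The notation $\lambda\gg0$ means that all coordinates of $\lambda$ are sufficiently large.

\begin{Prop}\label{cosp}
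a) For $I\subset J$ there is a unique $G$-map $c_{JI}:\cM(X_J)\to\cM(X_I)$ with the following property. For every $K$ and every continuous section $s$ of $\pi$ on a neighborhood of $b_J$ in $B$,
$$c_{JI}\big(K\lambda s(b_J)\big)=K\lambda s(b_I+\lambda)\qquad\text{for }\lambda\in\Z^{J\setminus I},\ \lambda\gg0.$$

b) The map $c_{JI}$ commutes with $\Lambda_I$, and $c_{JI}c_{J'J}=c_{J'I}$ for $I\subset J\subset J'$.

c) For each $K$ there is $n$ such that $c_{JI}(o)=o$ for all $o\in O_J$ with $o_\sigma\ge n$ for all $\sigma\in J\setminus I$.
\end{Prop}

\begin{proof}
a) Fix $K$. A germ of a section of $E\to B$ is determined by its value. So at level $K$ the required property says that for each $m\in\cM_J$,
\begin{equation}\label{char}
c_{JI}(\lambda m)=\lambda m\quad\text{in }k[O]\qquad\text{for }\lambda\in\Z^{J\setminus I},\ \lambda\gg0,
\end{equation}
where the bound may depend on $m$. For fixed $m$ and $h$, Lemma \ref{model}(a) gives
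\begin{equation}\label{almost}
\lambda m\in\cM_I\quad\text{and}\quad h_I(\lambda m)=\lambda h_Jm\qquad\text{for }\lambda\gg0.
\end{equation}

By Proposition \ref{finite}, $\cM_J$ has a finite presentation over $H_K$, say with generators $m_i$. The elements $\lambda m_i$ generate $\cM_J$ with the same relations, so \eqref{char} determines $c_{JI}$. By \eqref{almost}, for $\lambda\gg0$ they also satisfy these relations in $\cM_I$. Hence there is an $H_K$-map $c_\lambda:\cM_J\to\cM_I$ with $c_\lambda(\lambda m_i)=\lambda m_i$. Expressing a fixed $m$ in the generators and using \eqref{almost} again, we get $c_\lambda(\lambda m)=\lambda m$ for $\lambda\gg0$. Take for $m$ the translates of the $m_i$ by $1_\sigma$, $\sigma\in J\setminus I$. This shows that $c_\lambda=c_{\lambda+1_\sigma}$ for $\lambda\gg0$. So $c_\lambda$ is eventually constant, and its value satisfies \eqref{char}.

For $K_1\subset K$, averaging over $K$ takes the measure $K_1x$ to the measure $Kx$. By uniqueness, the map of level $K_1$ therefore restricts to the map of level $K$. Together these maps define $c_{JI}$.

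b) Equivariance follows from uniqueness. Let $m_i$ generate $\cM_{J'}$. First fix $\lambda'\in\Z^{J'\setminus J}$ sufficiently large, and then take $\lambda\in\Z^{J\setminus I}$ sufficiently large. By \eqref{char} and $\Lambda_J$-equivariance of $c_{J'J}$, each of the three maps fixes the elements $\lambda\lambda'm_i$ of $k[O]$. These elements generate $\cM_{J'}$, which proves transitivity.

c) Suppose not. Then there is a sequence $o^{(n)}\in O_J$, whose coordinates in $J\setminus I$ tend to infinity, with $c_{JI}(o^{(n)})\ne o^{(n)}$. Pass to a subsequence along which $\alpha$ is constant and each coordinate in $I_\alpha\setminus J$ is either constant or tends to infinity. Let $J'$ be the union of $J$ and the coordinates of the second kind. After translating by $\Lambda_I$, we have $o^{(n)}=\lambda_no$, where $o\in O_{J'}$ is fixed and all coordinates of $\lambda_n\in\Z^{J'\setminus I}$ tend to infinity. For large $n$, \eqref{char} and equivariance show that both $c_{J'I}$ and $c_{J'J}$ fix $o^{(n)}$. By (b) so does $c_{JI}$, a contradiction.
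\end{proof}

Order $\Sigma$ and give the maps $c_{JI}$ with $|J\setminus I|=1$ the usual simplicial signs. By (b) we obtain the complex $\fD_X$ of the introduction.

\begin{Rem}\label{same}
The maps of \cite{BK,SV} match $K$-orbits near infinity by means of a local identification of a toroidal embedding with the normal bundle to a stratum. Such an identification gives local sections of the deformation to the normal bundle, and hence of $\pi$. By the uniqueness in (a), those maps, written in terms of measures, agree with $c_{JI}$.
\end{Rem}

\subsection{The resolution}\label{res}
Fix $K$. Fix also a homomorphism from $R=k[x_1,\dots,x_d]$ to the center of $H_K$ such that all the $\cM_I$ are finite over $R$. By Proposition \ref{finite}, any surjection onto the center will do.

Let $C_I=\Hom_k(\cM_I,R)$ be the module of all functions $O_I\to R$. It is a right module over $H_K\otimes_kR$, where the second factor acts on the values. These modules form the complex $\mathfrak C=\Hom_k(\fD_X^K,R)$. For $n\ge0$ put
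$$O_I^n=\{o\in O_I:\ o_\sigma\ge n\text{ for all }\sigma\in I\}.$$
This is a subset of $O_\emptyset$, and it is the intersection of the subsets $O^n_{\{\sigma\}}$ with $\sigma\in I$. Let $C_I^0\subset C_I$ consist of the functions which vanish on some $O_I^n$. By Lemma \ref{model}(b) it is a submodule. Note that $C^0_\emptyset=0$.

For $0\le j\le r$, let $C^{(j)}\subset C_\emptyset$ consist of the functions supported on finitely many orbits of $\Z^j\subset\Z^r$. For $j\ge1$, let $C^{(j)}_\pm$ consist of the functions supported on finitely many sets $(\Z^{j-1}\times\pm\Z_{\ge0})\,o$. These are submodules, because the matrix of $h_\emptyset$ is $\Z^r$-invariant and has finite rows and columns. We have $C^{(0)}=\Cc(X)^K\otimes_kR$, and exact sequences
\begin{equation}\label{half}
0\to C^{(j-1)}\to C^{(j)}_+\oplus C^{(j)}_-\to C^{(j)}\to0.
\end{equation}

\begin{Prop}\label{germs}
The $C_I^0$ form a subcomplex $\mathfrak C^0\subset\mathfrak C$, and $\mathfrak C/\mathfrak C^0$ is a resolution of $C^{(r)}$.
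\end{Prop}

\begin{proof}
By Proposition \ref{cosp}(c), for large $n$ the functions $f\circ c_{JI}$ and $f$ agree on $O_J^n$, for every $f\in C_I$. So $\mathfrak C^0$ is a subcomplex. The quotient is the direct limit over $n$ of the complexes
$$\operatorname{Fun}(O_\emptyset,R)\to\bigoplus_{|I|=1}\operatorname{Fun}(O_I^n,R)\to\cdots\to\operatorname{Fun}(O^n_\Sigma,R),$$
whose differentials are signed restriction maps. Such a complex is a product over $o\in O_\emptyset$. The factor at $o$ is the augmented cochain complex of the simplex with vertex set $\{\sigma:o_\sigma\ge n\}$, and is acyclic unless this set is empty. The points for which it is empty form finitely many $\Z^r$-orbits, and they exhaust $O_\emptyset$ as $n$ grows.
\end{proof}

On a module over $H_K\otimes R$, an element $z\in R$ acts in two ways. Write $z'$ for its action through $H_K$, and $z''$ for its action through the second factor. For a complex $W$ of such modules, let $\delta(W)$ be the Koszul complex of the operators $x_i'-x_i''$, with Koszul degrees $-d,\dots,0$. This defines an exact functor to the derived category of right $H_K$-modules. On the cohomology of $\delta(W)$ we have $z'=z''$ for all $z$.

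The next statement plays the role of \cite[Propositions 2.6 and 3.6]{BBK}.

\begin{Prop}\label{vanish}
The complexes $\delta(C_I^0)$ and $\delta(C^{(j)}_\pm)$ are acyclic.
\end{Prop}

\begin{proof}
If $W=C_I^0$ with $I\ne\emptyset$, put $t=\sum_{\sigma\in I}1_\sigma$. If $W=C^{(j)}_\pm$, put $I=\emptyset$ and let $t$ be $\mp$ the $j$-th basis vector of $\Z^r$. In both cases $t\in\Lambda_I$. Define $(\tau f)(o)=f(to)$. For $f\in W$ and any $z_i\in R$, the series $\sum_{i\ge0}z_i''\tau^if$ is finite at each point, and its sum again satisfies the support condition defining $W$. Thus $W$ is a module over $R[[\tau]]$, with $R$ acting on values.

Since $\cM_I$ is finite over $R$, its endomorphism $t^{-1}$ satisfies a monic equation over $R$. Hence $1+z_1t+\dots+z_lt^l=0$ on $\cM_I$, for some $z_i\in R$. So the operator $1+\sum z_i'\tau^i$ is zero on $W$. The operator $1+\sum z_i''\tau^i$ is invertible on $W$, since it is a unit of $R[[\tau]]$. The two operators induce the same endomorphism of the cohomology of $\delta(W)$, which therefore vanishes.
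\end{proof}

\subsection{The main result}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{germs} and \ref{vanish}, together with \eqref{half}, give
$$\delta(\mathfrak C)\cong\delta(\mathfrak C/\mathfrak C^0)\cong\delta(C^{(r)})\cong\delta(C^{(0)})[r].$$
We compute both ends. The operators $x_i'-x_i''$ form a regular sequence on $C^{(0)}=\Cc(X)^K\otimes_kR$, with quotient $\Cc(X)^K$. So $\delta(C^{(0)})\cong\Cc(X)^K$. For the same reason $\delta(\fD_X^K\otimes_kR)$ is a resolution of $\fD^K_X$ by left $H_K\otimes R$-modules. Its terms are free over the second factor $R$, since the $\cM_I$ are free over $k$. By self-duality of the Koszul complex, its $R$-dual is $\delta(\mathfrak C)[-d]$. We obtain
\begin{equation}\label{level}
\RHom_R(\fD_X^K,R)[d]\cong\Cc(X)^K[r]
\end{equation}
in the derived category of right $H_K$-modules.

Given a summand of fixed depth, take $K$ small enough for it, and let $R$ surject onto the center of $H_K$. By \eqref{poly}, the corresponding direct factor of \eqref{level} is an isomorphism $\bS(\fD_X)\cong\Cc(X)[r]$ on that summand. Taking the sum over all depths gives the first assertion of (b). The second follows from \eqref{sym}, and (a) then follows from \eqref{adm}.
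\end{proof}

\section{The group case and algebraic consequences}\label{alg}

\subsection{The group case}\label{group}
Let $k$ be an algebraically closed field of characteristic zero, and let $X=G_1$ be a reductive group acted on by $G=G_1\times G_1$. Then $\Sigma$ is identified with the set of simple roots of $G_1$, and $r$ is the split rank of its center. We have $X_I=(G_1/U\times G_1/U^-)/L$ for a parabolic subgroup $LU$ of corank $|I|$. By Remark \ref{same}, $\fD_X$ is the cospecialization complex of \cite[\S2.2]{BBK}.

Its terms are obtained from the regular bimodule by a Jacquet functor followed by induction. So the $\cM_I$ are already finite over the center of the Hecke algebra of the first factor, and in \S\ref{res} we may let $R$ surject onto that center. Then \eqref{level} gives an isomorphism of complexes of bimodules $\Cc(G_1)[r]\cong\bS(\fD_X)$ in the derived category, with $\bS$ taken for the first factor alone. For a complex $M$ of $G_1$-modules with admissible cohomology we get
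$$\RHom_{G_1}(M,\Cc(G_1))[r]\cong\RHom_{G_1}(\fD_X,\check M)\cong\RHom_{G_1}(M,\check\fD_X),$$
equivariantly for the second factor. By \cite[Lemma 2.1]{BBK} the last complex is $DL(\check M)$. This is \eqref{bbk}.

\subsection{Aubert--Zelevinsky involution and multiplicities}
From now on $k=\CC$. The dimensions of the groups $\Ext_G^i(\Cc(X),M)$ are the homological multiplicities studied in \cite{AS1}. Write $\EP(V,M)=\sum(-1)^i\dim\Ext^i_G(V,M)$. By Proposition \ref{finite}, all the Ext groups below are finite dimensional.

\begin{Cor}
Let $M$ be irreducible, let $d$ be the dimension of its Bernstein component, and let $\widehat M$ be its Aubert--Zelevinsky dual. Then for all $i$,
$$\Ext_G^{d-r-i}(\Cc(X),\widehat M)^*\cong H^i(DL_X(\check M)).$$
In particular there is a spectral sequence
$$E_1^{a,b}=\bigoplus_{|I|=a}\Ext_G^b(\cM(X_I),\check M)\ \Longrightarrow\ \Ext_G^{d-r-a-b}(\Cc(X),\widehat M)^*,$$
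and
$$(-1)^{d-r}\EP(\Cc(X),\widehat M)=\sum_{I\subset\Sigma}(-1)^{|I|}\EP(\cM(X_I),\check M).$$
\end{Cor}

\begin{proof}
For finitely generated $V$, the duality theorem of Schneider and Stuhler, in the form proved in \cite{NP}, gives $\Ext^j_G(M,V)\cong\Ext_G^{d-j}(V,\widehat M)^*$. Apply it to the relevant Bernstein component of $\Cc(X)$, with $j=i+r$, and use Theorem \ref{main}(a). The spectral sequence comes from filtering $\fD_X$ by degree, and the last formula follows by taking Euler characteristics.
\end{proof}

\subsection{Cohen--Macaulay property}
The regular bimodule is Cohen--Macaulay over the Bernstein center \cite[Proposition 3.1]{BBK}. For spherical varieties this property holds in some cases and fails in others \cite{AS2}. Theorem \ref{main} shows that the failure is measured by the cohomology of $\fD_X$.

Let $V\ne0$ be a Bernstein component of $\Cc(X)$, and let $Z$ be the center of that component. Let $\fD$ be the part of $\fD_X$ in the contragredient component. Write $\dim V$ for the dimension of the support of $V$ in $\operatorname{Spec}Z$. Write $\operatorname{depth}V$ for the minimum of the depths of $V^K$ at maximal ideals of $Z$, with $K$ small. We call $V$ Cohen--Macaulay if these two numbers are equal.

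\begin{Cor}
We have $\bS V\cong\fD[r]$. The support of $H^{-j}(\fD)$ has dimension at most $j+r$. The smallest and the largest $j$ with $H^{-j}(\fD)\ne0$ are $\operatorname{depth}V-r$ and $\dim V-r$. In particular, $V$ is Cohen--Macaulay if and only if $\fD$ has cohomology in a single degree.
\end{Cor}

\begin{proof}
The terms of $\fD^K$ are finite over $Z$, so $\bS\bS\fD\cong\fD$. The first assertion now follows from Theorem \ref{main}(b). Hence $H^{-j}(\fD)^K\cong\Ext_Z^{-j-r}(V^K,\omega_Z)$. By local duality, the completion of this module at a maximal ideal $\mathfrak m$ is the Matlis dual of $H^{j+r}_{\mathfrak m}(V^K)$. The remaining assertions are the standard support bound for these Ext modules and the description of depth and dimension by local cohomology.
\end{proof}

\end{document}
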